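\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\im}{Im}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\sph}{\mathbf{S}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vphi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{Exotic $7$-spheres with almost maximal diameter}
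\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
It is shown that every homotopy $7$-sphere carries $\SO(3)$-invariant metrics with sectional curvature at least $1$ and diameter arbitrarily close to $\pi$, and that all $28$ such spheres converge, without collapse, to a single Alexandrov space.  Consequently, neither the diameter sphere theorem nor Perelman's stability theorem holds in the smooth category.  In addition, the moduli space of positively curved metrics on each homotopy $7$-sphere has infinitely many path components.
\end{abstract}

\maketitle

A closed Riemannian manifold with sectional curvature $\sec \geq 1$ has diameter at most $\pi$ and, by a theorem of Toponogov, equality holds only for the round sphere.  Grove and Shiohama \cite{GS} proved that such a manifold is homeomorphic to a sphere as soon as its diameter exceeds $\pi/2$.  It has been a long-standing question whether it must also be diffeomorphic to the standard sphere: see \cite{GW, Wi}.  The first place to look for a counterexample is dimension seven, where the oriented homotopy spheres form a cyclic group $\Theta_7$ of order $28$ \cite{KM}.

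Let $g_0$ denote the round metric of curvature $1$ on $\sph^{n-1}$ and, for $0 < \eta < 1$, let
$$
X^n_\eta = \left([0,\pi] \times \sph^{n-1},\ d\tau^2 + \eta^2 \sin^2\!\tau \; g_0\right)
$$
be the spherical suspension of a round sphere of radius $\eta$.  This is an $n$-dimensional Alexandrov space of curvature $\geq 1$ and diameter $\pi$, which is smooth away from its two poles.

\begin{theorem}
\label{T:A}
There is an $\eta > 0$ such that, for every $\ve > 0$, every homotopy $7$-sphere admits an $\SO(3)$-invariant Riemannian metric with
$$
\sec \geq 1 \quad \text{and} \quad \diam > \pi - \ve
$$
whose Gromov-Hausdorff distance from $X^7_\eta$ is less than $\ve$.  Moreover, the complement of two balls of radius less than $\ve$ is isometric, as a Riemannian manifold, to the complement of two balls about the poles of $X^7_\eta$.
\end{theorem}

By Toponogov's theorem, the bound on the diameter is optimal.  Non-negative curvature was first found on an exotic sphere by Gromoll and Meyer \cite{GM}, and then on all Milnor spheres by Grove and Ziller \cite{GZ}.  Goette, Kerin and Shankar \cite{GKS} constructed $\SO(3)$-invariant, non-negatively curved metrics on all exotic $7$-spheres.  Very recently, Ouyang \cite{Ou} obtained positive curvature on the Gromoll-Meyer sphere, and He, Liu and Yau \cite{HLY} obtained it on every homotopy $7$-sphere.  Their method has since been extended to other dimensions \cite{CDN, CDNZ, DHZ, GG1, GG2} and to strongly positive curvature \cite{LLY}.  These existence theorems give no lower bound for the diameter in terms of the minimum of the curvature, and it is this bound which is the point of Theorem \ref{T:A}.

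According to Perelman's stability theorem (see \cite{Ka}), if closed $n$-manifolds with a common lower bound on sectional curvature converge to a compact space of dimension $n$, then all but finitely many of them are homeomorphic.  The \emph{diffeomorphism stability question}, or \emph{smooth stability conjecture} \cite[Question 1.9]{Wi}, asks whether they are diffeomorphic.  This is true in dimension four, by the work of Pro and Wilhelm \cite{PW}, and Grove and Wilhelm \cite{GW} showed that a positive answer in general would imply the differentiable version of the diameter sphere theorem.

\begin{corollary}
\label{C:B}
Diffeomorphism stability fails in every dimension $n \geq 7$.  More precisely, there are two closed, non-diffeomorphic $n$-manifolds, each carrying a sequence of metrics with $\sec \geq 0$, such that both sequences converge to the same compact, $n$-dimensional Alexandrov space.  If $n = 7$, one may take $\sec \geq 1$.
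\end{corollary}

Theorem \ref{T:A} is deduced from a statement about the standard $6$-sphere.  Let $G = \sph^3$ be the group of unit quaternions, let $W$ be an orthogonal representation of $G$ of dimension $m \geq 2$, and let $\sph^m$ be the unit sphere in $W \oplus \R$, where $G$ acts trivially on $\R$.  A smooth map $\beta : \sph^m \to G$ is called \emph{equivariant} if $\beta(g \cdot y) = g \beta(y) g^{-1}$, and in this case
$$
\sigma_\beta(y) = \beta(y)^{-1} \cdot y
$$
defines a diffeomorphism of $\sph^m$.  Such a diffeomorphism need not be isotopic to the identity.  Indeed, one of them generates $\pi_0 \Diff^+(\sph^6) \cong \Theta_7$.

\begin{theorem}
\label{T:C}
For every $W$ and every equivariant map $\beta$, the metrics $g_0$ and $\sigma_\beta^* g_0$ on $\sph^m$ are joined by a smooth path of $G$-invariant metrics of positive sectional curvature.
\end{theorem}

The curvature mechanism behind Theorem \ref{T:C} is due to He, Liu and Yau \cite{HLY}, and was formulated for general representations by Deng, Hu and Zhang \cite{DHZ}: a principal $\sph^3$-bundle with small fibres is positively curved wherever the base is positively curved and the fibre radius is sufficiently concave, while convexity of the radius can be tolerated on planes which are horizontal for a second action.  In those articles the mechanism is applied to the two halves of an exotic sphere, which are then glued.  Here it is applied one dimension lower, to a path of connections on a trivial bundle over the equator, and the outcome is an isotopy.  The isotopy can be traversed inside an arbitrarily small ball about a sharp cone point, in the spirit of the necks of Gromov and Lawson \cite{GL} and Perelman \cite{Pe}, and this leaves the rest of the metric free to be chosen.  Isotopies can also be concatenated, so that different representations may be combined.  Recall that a spin manifold of positive scalar curvature has vanishing $\alpha$-invariant \cite{Hi}.

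\begin{theorem}
\label{T:D}
\hspace*{1mm}
\begin{enumerate}
\item[(a)] For a closed manifold $M$ of dimension $5 \leq n \leq 10$, the following are equivalent:
\begin{enumerate}
\item[(i)] $M$ admits a metric with $\sec \geq 1$ and $\diam > \pi/2$;
\item[(ii)] for every $\ve > 0$, $M$ admits a metric with $\sec \geq 1$ and $\diam > \pi - \ve$;
\item[(iii)] $M$ is a homotopy sphere with $\alpha(M) = 0$.
\end{enumerate}
\item[(b)] If $n \geq 7$, $n \equiv 3$ mod $4$ and $n \not\equiv 255$ mod $256$, then some exotic $n$-sphere satisfies {\rm (ii)}.
\item[(c)] Each of $\CP^4$ and $\CP^5$ has an exotic smooth structure which admits, for every $\ve > 0$, a metric with $\sec \geq 1$ and $\diam > \pi/2 - \ve$.
\end{enumerate}
\end{theorem}

It is natural to ask whether the equivalence in (a) holds for all $n \geq 5$.  This is not proved here, not even for spheres which bound parallelisable manifolds, and diffeomorphism stability in dimensions five and six is likewise left undecided.

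Finally, running through the same isotopy repeatedly gives rise to inequivalent metrics.  For non-negative curvature on homotopy $7$-spheres, the following result is due to Dessai \cite{De} and Goodman \cite{Go}.

\begin{theorem}
\label{T:E}
The moduli space of positively curved metrics on any homotopy $7$-sphere has infinitely many path components.  The same is true of the standard sphere $\sph^n$, for each $n$ as in Theorem \ref{T:D}(b).
\end{theorem}

The article has four sections.  Section \ref{S:Prelim} collects the topological input and the curvature formulae which will be needed.  Theorem \ref{T:C} is proved in Section \ref{S:Isotopy}.  In Section \ref{S:Diam}, an isotopy is converted into metrics of large diameter, which yields Theorem \ref{T:A}, Corollary \ref{C:B} and Theorem \ref{T:D}.  Section \ref{S:KS} contains the proof of Theorem \ref{T:E}.  No curvature result from the recent preprints is assumed.  The only statements taken from them are parts (c) and (d) of Theorem \ref{T:models}, which are topological and play no role in dimension seven.


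\section{Preliminaries}
\label{S:Prelim}

\subsection{Twisted spheres} \hspace*{1mm}\\
\label{SS:Twisted}

For $\vphi \in \Diff^+(\sph^m)$, let $\Sigma_\vphi = \DD^{m+1} \cup_\vphi \DD^{m+1}$ be the corresponding twisted sphere.  The assignment $\vphi \mapsto \Sigma_\vphi$ is a homomorphism to the group $\Theta_{m+1}$ of oriented homotopy spheres.

If $\beta : \sph^m \to G$ is equivariant, then $\beta \circ \sigma_\beta = \beta$.  Hence, $\sigma_\beta$ is a diffeomorphism with inverse $y \mapsto \beta(y) \cdot y$, and it commutes with the action of $G$.  It preserves orientation, as will be apparent from the reduction at the start of Section \ref{S:Isotopy}.  The twisted sphere $\Sigma_{\sigma_\beta}$ will be said to \emph{arise from} $W$.  In the following list, $G$ acts trivially on $\R$, by left multiplication on $\HH$ and by conjugation on $\im \HH$.

\begin{thm}
\label{T:models}
\hspace*{1mm}
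\begin{enumerate}
\item[(a)] {\rm \cite[Thm.\ 1 and Sec.\ 4]{DPR}} A generator of $\Theta_7$ arises from $\im\HH \oplus \im\HH$.
\item[(b)] {\rm \cite{Sp}} The generator of $\Theta_8 \cong \Z_2$ arises from $\HH \oplus \im\HH$, and a generator of $\ker \alpha \cong \Z_3 \subset \Theta_{10}$ arises from $\R^2 \oplus \HH \oplus \im\HH$.
\item[(c)] {\rm \cite[Secs.\ 2--4]{CDNZ}} The group $\ker \alpha \cong \Z_2 \oplus \Z_2 \subset \Theta_9$ is generated by a sphere arising from $\HH^2$ and a sphere arising from $\R \oplus \HH \oplus \im\HH$.
\item[(d)] {\rm \cite[Thm.\ A and its proof]{GG2}} If $l \geq 2$ and $l \not\equiv 63$ mod $64$, then a homotopy $(4l+3)$-sphere with non-zero Eells-Kuiper invariant arises from $\R^2 \oplus \HH^l$.
\end{enumerate}
\end{thm}

In (a), $\sph^6$ is the unit sphere in $\im\HH \oplus \HH$, with $G$ acting by conjugation on both summands, and $\beta$ is the smooth extension of the map $(p,w) \mapsto w \, e^{\pi p} \, w^{-1}$.  The action of $G$ is effectively one of $\SO(3)$.

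\subsection{Principal bundles with fibres of varying size} \hspace*{1mm}\\
\label{SS:Bundles}

Let $Q$ be the standard inner product on the Lie algebra $\im\HH$ of $G$, with orthonormal basis $\xi_1, \xi_2, \xi_3 = i,j,k$, so that $(G,Q)$ has curvature $1$.  Given a Riemannian manifold $(B,g_B)$, a principal connection $\omega$ on $B \times G$ with curvature $\Omega$, and a function $r : B \to (0,\infty)$, consider the metric
\begin{equation}
\label{E:metric}
\hat g = g_B + r^2 Q(\omega, \omega)
\end{equation}
on $B \times G$.  Write two tangent vectors as $X + U$ and $Y + V$, where $X, Y \in \ker \omega$ are identified with their projections to $B$, and $U$, $V$ are tangent to the fibre.  Let $U^a = r\,Q(\omega(U), \xi_a)$, define $V^a$ in the same way, and set
$$
Z_a = U^a Y - V^a X, \quad \zeta_0 = |X \wedge Y|, \quad \zeta_1 = \Big(\sum_a |Z_a|^2\Big)^{1/2}, \quad \zeta_2 = |U \wedge V|.
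$$
The unnormalised sectional curvatures of $\hat g$ and $g_B$ are denoted by $\hat k$ and $k_B$.  The following computation is essentially that of \cite[Sec.\ 3]{HLY}.

\begin{lem}
\label{L:curv}
One has
$$
\hat k(X+U, Y+V) = k_B(X,Y) - \frac1r \sum_a \Hess r\,(Z_a, Z_a) + \frac{1 - |dr|^2}{r^2}\, \zeta_2^2 + \mathcal E,
$$
where $\mathcal E = 0$ on any open set on which $\omega$ is flat.  If $|dr| \leq r \leq 1$, then
$$
|\mathcal E| \leq C \left(r^2 \zeta_0^2 + r^2 \zeta_1^2 + r \zeta_0 \zeta_1 + r \zeta_1 \zeta_2 + \zeta_0 \zeta_2\right),
$$
where $C$ depends only on $\dim B$ and on upper bounds for $|\Omega|$ and $|\nabla \Omega|$, measured with $g_B$ and $Q$.
\end{lem}

\begin{proof}
Indices $i,j,k,l$ refer to the base and $a,b,c$ to the fibre, and repeated indices are summed.  Let $e^i$ be an orthonormal coframe on $B$ with connection forms $\check\vartheta^i_j$, and put $e^a = r \omega^a$, $f = \log r$, $\Omega^a = \frac12 \Omega^a_{ij}\, e^i \wedge e^j$ and $[\xi_b, \xi_c] = c_{abc}\, \xi_a$.  Then
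$$
d e^a = df \wedge e^a + r\,\Omega^a - \frac{1}{2r}\, c_{abc}\, e^b \wedge e^c,
$$
so that the connection forms of $\hat g$ are
$$
\vartheta^i_j = \check\vartheta^i_j - \frac r2\, \Omega^a_{ij}\, e^a, \qquad
\vartheta^a_i = \frac r2\, \Omega^a_{ij}\, e^j + f_i\, e^a, \qquad
\vartheta^a_b = -\frac{1}{2r}\, c_{abc}\, e^c .
$$
At a point where the $\check\vartheta^i_j$ vanish, $d\Omega^a_{ij} = \Omega^a_{ij;k}\, e^k - r^{-1} c_{abc}\, \Omega^c_{ij}\, e^b$.  Therefore, the curvature forms $R = d\vartheta + \vartheta \wedge \vartheta$ are given by
\begin{align*}
R^i_j &\equiv \check R^i_j - \frac{r^2}{2}\, \Omega^a_{ij}\, \Omega^a - \frac{r^2}{4}\, \Omega^a_{ik} \Omega^a_{jl}\, e^k \wedge e^l \pmod{e^a}, \\
R^a_i &= \frac r2 \left(\Omega^a_{ij;k} + f_k \Omega^a_{ij} + f_i \Omega^a_{kj}\right) e^k \wedge e^j - \frac r2\, f_j \Omega^b_{ji}\, e^a \wedge e^b \\
&\qquad + \Big(-\frac{r_{ij}}{r}\, \delta_{ab} - \frac14\, c_{abc}\, \Omega^c_{ij} + \frac{r^2}{4}\, \Omega^a_{kj} \Omega^b_{ki}\Big)\, e^b \wedge e^j, \\
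R^a_b &= \frac{1}{r^2}\, e^a \wedge e^b - \frac12\, c_{abc}\, \Omega^c - \vartheta^a_i \wedge \vartheta^b_i ,
\end{align*}
where $\check R^i_j$ are the curvature forms of $B$ and $r_{ij}$ the components of $\Hess r$.

The bivector $(X+U) \wedge (Y+V)$ is the sum of $X \wedge Y$, $e_a \wedge Z_a$ and $U \wedge V$, whose norms are $\zeta_0$, $\zeta_1$ and $\zeta_2$.  Evaluate the curvature operator on this sum.  The terms not involving $\Omega$ are the three displayed in the statement.  Of the others, the first line above contributes $O(r^2 \zeta_0^2)$.  The first two terms of $R^a_i$ contribute $O(r \zeta_0 \zeta_1)$ and $O(r \zeta_1 \zeta_2)$, its last term contributes $O(r^2 \zeta_1^2)$, and the horizontal part of $R^a_b$ contributes $O(\zeta_0 \zeta_2)$.  By the symmetry of the curvature operator, the only term left is
$$
-\tfrac14\, c_{abc}\, \Omega^c(Z_a, Z_b) = -\tfrac14\, c_{abc}\, (U^a V^b - V^a U^b)\, \Omega^c(X,Y),
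$$
which is $O(\zeta_0 \zeta_2)$ as well.
\end{proof}

It will also be used that the curvature operator of a doubly warped product $dt^2 + F(t)^2 g_0 + H(t)^2 d\phi^2$ on $I \times \sph^m \times \sph^1$ has eigenvalues
\begin{equation}
\label{E:warped}
-\frac{F''}{F}, \qquad \frac{1 - (F')^2}{F^2}, \qquad -\frac{H''}{H}, \qquad -\frac{F'H'}{FH},
\end{equation}
and that only the first two occur for the metric $dt^2 + F^2 g_0$ on $I \times \sph^m$.

\subsection{The Kreck-Stolz invariant} \hspace*{1mm}\\
\label{SS:KS}

To a metric $g$ of positive scalar curvature on an oriented homotopy sphere $\Sigma$ of dimension $4l+3 \geq 7$, Kreck and Stolz assign a number $s(\Sigma, g)$ with the following properties \cite[Props.\ 2.13, 2.14]{KS}.
\begin{enumerate}
\item It is constant along paths of such metrics, and $|s|$ is constant on the path components of their moduli space.
\item It is additive under the connected sum of Gromov and Lawson \cite{GL}.
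\item If $s(\Sigma, g) = 0$, then the Eells-Kuiper invariant $\mu(\Sigma) \in \mathbb{Q}/\Z$ vanishes.
\end{enumerate}
The last property holds because $s$ is the sum of the index of the Dirac operator on a spin coboundary and the topological expression which, reduced modulo the possible values of this index, defines $\mu$ up to normalisation.  In dimension seven, $\mu$ is non-zero on every exotic sphere \cite{EK}.


\section{An isotopy of positively curved metrics}
\label{S:Isotopy}

Write points of $W \oplus \R$ as $(x,z)$, and fix an equivariant map $\beta : \sph^m \to G$.  The north pole $N = (0,1)$ is fixed by $G$, so $\beta(N) = \pm 1$.  Replacing $\beta$ with $-\beta$ composes $\sigma_\beta$ with an orientation-preserving isometry and does not alter $\sigma_\beta^* g_0$, so assume that $\beta(N) = 1$.  By sliding points along meridians, one obtains a smooth family of $G$-maps $p_u : \sph^m \to \sph^m$, $u \in [0,1]$, such that $p_0 = \id$ and $p_1$ sends $\{z \geq -\frac34\}$ to $N$.  The pullbacks of $g_0$ by the diffeomorphisms $\sigma_{\beta \circ p_u}$ form a path of invariant metrics of constant curvature.  In proving Theorem \ref{T:C}, it may therefore be assumed that
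\begin{equation}
\label{E:support}
\beta \equiv 1 \quad \text{on } \{z \geq -\tfrac34\}.
\end{equation}

\subsection{Star quotients over an ovaloid} \hspace*{1mm}\\
\label{SS:Star}

Let $\psi : \R \to \R$ be a smooth function with $\psi'' > 0$ and $\psi(z) = z^2$ for $z \leq 0$.  Then
$$
B = B_\psi = \{\Phi = 1\} \subset W \oplus \R, \qquad \text{where } \Phi(x,z) = |x|^2 + \psi(z),
$$
is a closed, $G$-invariant hypersurface with positive-definite second fundamental form $h = \Hess \Phi / |\nabla \Phi|$.  Its induced metric $g_B$ is positively curved.  Radial projection identifies $B$ equivariantly with $\sph^m$, and the two hypersurfaces coincide in $\{z \leq 0\}$.  From now on, $z$ denotes the height function of $B$.

As in the construction of Gromoll and Meyer \cite{GM}, the principal right action on $B \times G$ commutes with the free \emph{star action} $g \star (y,q) = (g \cdot y, gq)$.  The quotient map for the star action is
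$$
\pi : B \times G \to B \cong \sph^m, \qquad \pi(y,q) = q^{-1} \cdot y.
$$
If $r$ is a function of $z$ and the connection $\omega$ is star invariant, then the metric \eqref{E:metric} is invariant under both actions.  Thus, it induces a metric $\bar g(r, \omega)$ on $\sph^m$ for which $\pi$ is a Riemannian submersion, and the principal action descends to show that $\bar g(r,\omega)$ is $G$-invariant.  By the Gray-O'Neill formula, $\bar g(r,\omega)$ is positively curved wherever $\hat g$ is positively curved on $\pi$-horizontal planes.

The flat connection $\omega_0 = q^{-1} dq$ is star invariant.  Since $\beta$ is equivariant, the gauge transformation $\hat\beta(y,q) = (y, \beta(y) q)$ commutes with the star action, and $\pi \circ \hat\beta = \sigma_\beta \circ \pi$.  Consequently, the connections
$$
\omega_u = (1-u)\, \omega_0 + u\, \hat\beta^* \omega_0, \qquad u \in [0,1],
$$
are star invariant, and
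\begin{equation}
\label{E:ends}
\bar g(r, \omega_1) = \sigma_\beta^*\, \bar g(r, \omega_0).
\end{equation}
By \eqref{E:support}, $\omega_u = \omega_0$ over $\{z \geq -\frac34\}$.  The fibre radius will be an affine function of the height, namely,
$$
r_\lambda = r_0 - \lambda\, r_0^3\, z,
$$
for constants $r_0 > 0$ and $\lambda \geq 0$.  Its Hessian on $B$ is
\begin{equation}
\label{E:Hess}
\Hess r_\lambda = \lambda\, r_0^3\, \frac{\psi'(z)}{|\nabla \Phi|}\, h .
\end{equation}

\subsection{Curvature estimates} \hspace*{1mm}\\
\label{SS:Estimates}

The first estimate, which is a form of \cite[Prop.\ 3.1]{HLY}, concerns the round cap $D = \{z \leq -\frac12\}$.  Note that $D$ does not depend on $\psi$.

\begin{lem}
\label{L:cap}
There is a $\Lambda > 0$, depending only on $\beta$, such that, for all sufficiently small $r_0$ and all $u \in [0,1]$, the metric $g_B + r_\Lambda^2\, Q(\omega_u, \omega_u)$ has positive sectional curvature on $D \times G$.
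\end{lem}

\begin{proof}
By compactness, the constant $C$ of Lemma \ref{L:curv} can be chosen to serve for all $\omega_u$ over $D$.  Set $\Lambda = 16(C^2 + C + 1)$ and $r = r_\Lambda$, and suppose that $\Lambda r_0^2 \leq \frac12$ and $r_0 \leq \frac14$.  On $D$ one then has $r_0 \leq r \leq 2 r_0$ and $|dr| \leq r \leq \frac12$, while
$$
-\frac1r \Hess r = \frac{\Lambda r_0^3\, |z|}{r}\, g_B \geq \frac{\Lambda}{16}\, r^2 g_B .
$$
With $a = \zeta_0$, $b = r \zeta_1$ and $c = \zeta_2 / r$, Lemma \ref{L:curv} yields
$$
\hat k \geq a^2 + \frac{\Lambda}{16}\, b^2 + \frac12\, c^2 - C \left(r^2 a^2 + b^2 + ab + r\, bc + r\, ac\right).
$$
At $r = 0$, the right-hand side is the positive-definite quadratic form $a^2 - C ab + (C^2+1) b^2 + \frac12 c^2$.  Hence, it is positive definite for small $r_0$.
\end{proof}

On the northern part of $B$, the radius $r_\lambda$ is convex and $\hat g$ has some negative curvature.  However, the horizontal planes are unaffected if $B$ is long enough.  Let $K_a(x,z) = (\xi_a \cdot x, 0)$ be the action fields on $B$, and set $c_W = \max_{|x| \leq 1} \sum_a |\xi_a \cdot x|^2$.

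\begin{lem}
\label{L:flat}
Suppose that $\psi' \leq \kappa$, where $\kappa > 0$ and $8 \Lambda \kappa\, c_W \leq 1$.  If $r_0 \leq 1$ and $\Lambda r_0^2 \max_B |z| \leq \frac12$, then, for every $\lambda \in [0, \Lambda]$, the metric $g_B + r_\lambda^2\, Q(\omega_0, \omega_0)$ is positively curved on all $\pi$-horizontal planes.
\end{lem}

\begin{proof}
Write $r = r_\lambda$, so that $r \geq r_0/2$ and $|dr| \leq 1$.  It suffices to work at a point $(y,1)$, where the star orbit has tangent vectors $(K_a, \xi_a)$.  A vector $X + U$ is therefore $\pi$-horizontal if and only if $U^a = -\langle X, K_a \rangle / r$ for each $a$.  In particular, a horizontal plane projects injectively to $T_y B$, and it has a basis $X + U$, $Y + V$ for which $X$ and $Y$ are orthonormal with respect to $h$.  The Gauss equation then gives $k_B(X,Y) = 1$.

As $K_a$ has no component in the $z$-direction, $\langle \, \cdot \,, K_a \rangle = \frac12 |\nabla \Phi|\, h(\, \cdot \,, K_a)$ on $T_y B$.  It follows that
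\begin{align*}
h(Z_a, Z_a) &= \frac{\langle X, K_a \rangle^2 + \langle Y, K_a \rangle^2}{r^2}
= \frac{|\nabla \Phi|^2}{4 r^2} \left(h(X, K_a)^2 + h(Y, K_a)^2\right) \\
&\leq \frac{|\nabla \Phi|^2}{4 r^2}\, h(K_a, K_a) = \frac{|\nabla \Phi|}{2 r^2}\, |K_a|^2 .
\end{align*}
Since $|x| \leq 1$ on $B$, equation \eqref{E:Hess} now implies that
$$
\frac1r \sum_a \Hess r\,(Z_a, Z_a) \leq \frac{\lambda\, r_0^3\, \kappa\, c_W}{2 r^3} \leq 4 \Lambda \kappa\, c_W \leq \frac12 .
$$
By Lemma \ref{L:curv}, with $\mathcal E = 0$, one concludes that $\hat k(X+U, Y+V) \geq \frac12$.
\end{proof}

\subsection{The isotopy} \hspace*{1mm}\\
\label{SS:Path}

\begin{proof}[Proof of Theorem \ref{T:C}]
First choose $\Lambda$ as in Lemma \ref{L:cap}, and then $\kappa > 0$ with $8 \Lambda \kappa\, c_W \leq 1$.  Next choose $\psi$ by requiring that $\psi(0) = 0$ and that $\psi'$ be a function with positive derivative which equals $2z$ for $z \leq 0$ and is bounded above by $\kappa$.  Finally, choose $r_0$ small enough for both lemmas.  Each of the following is a smooth path of $G$-invariant, positively curved metrics on $\sph^m$.
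\begin{enumerate}
\item The metrics induced on the hypersurfaces $B_{(1-u) z^2 + u \psi}$, $u \in [0,1]$.  These join $g_0$ to $g_B$.
\item The Cheeger deformation \cite{Ch} of $g_B$, whose dual metrics are $g_B^{-1} + u \sum_a K_a \otimes K_a$, $u \in [0, r_0^{-2}]$.  For $u > 0$ this is the metric $\bar g(u^{-1/2}, \omega_0)$, which is positively curved because $\hat k \geq k_B(X,Y) > 0$ on horizontal planes when $r$ is constant.  The path ends at $\bar g(r_0, \omega_0)$.
\item The metrics $\bar g(r_\lambda, \omega_0)$, $\lambda \in [0, \Lambda]$, by Lemma \ref{L:flat}.
\item The metrics $\bar g(r_\Lambda, \omega_u)$, $u \in [0,1]$.  Here Lemma \ref{L:cap} applies over $D$, while Lemma \ref{L:flat} applies over $\{z > -\frac34\}$, where $\omega_u = \omega_0$.
\end{enumerate}
By \eqref{E:ends}, the fourth path ends at $\sigma_\beta^*\, \bar g(r_\Lambda, \omega_0)$.  Pulling back the first three paths by the equivariant diffeomorphism $\sigma_\beta$ and running through them in reverse, one arrives at $\sigma_\beta^* g_0$.  After a reparametrisation making each path stationary near its ends, the concatenation is smooth.
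\end{proof}


\section{Construction, curvature and diameter}
\label{S:Diam}

Call $\vphi \in \Diff^+(\sph^m)$ \emph{admissible} if $g_0$ and $\vphi^* g_0$ are joined by a smooth path of positively curved metrics.  Such paths can be pulled back, reversed and concatenated, so the admissible diffeomorphisms form a group.  By Theorem \ref{T:C}, this group contains every $\sigma_\beta$.

Fix an admissible $\vphi$ and a corresponding path $\gamma = (g_u)_{u \in \R}$, parametrised so that $g_u = g_0$ for $u \leq 0$ and $g_u = \vphi^* g_0$ for $u \geq 1$.  Let $k_0 > 0$ be a lower bound for the sectional curvatures of all the $g_u$.

\subsection{A paraboloidal cap} \hspace*{1mm}\\
\label{SS:Cap}

Choose a smooth function $F : [0,\infty) \to [0,\infty)$ with $F'' < 0$ on $(0,\infty)$, such that $F(t) = \sin t$ near $0$ and $F(t) = \frac12 \sqrt t$ for $t \geq 1$.  This is possible because $F'(1) = \frac14 < F(1) = \frac12 < 1$.  For $\theta \in (0,1)$, set
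$$
u(t) = \theta \log(\theta t) \qquad \text{and} \qquad T = \theta^{-1} e^{1/\theta},
$$
so that $u$ runs from $0$ to $1$ as $t$ runs from $\theta^{-1}$ to $T$.

\begin{lem}
\label{L:neck}
If $\theta$ is sufficiently small, then $dt^2 + F(t)^2 g_{u(t)}$ defines, in polar coordinates, a smooth metric of positive sectional curvature on $\R^{m+1}$.
\end{lem}

\begin{proof}
Near the origin the metric has constant curvature $1$.  For $t \notin [\theta^{-1}, T]$ it is a warped product with a round sphere, and \eqref{E:warped} applies because $F'' < 0$ and $0 < F' < 1$.

For $t \in [\theta^{-1}, T]$, the level set of $t$ carries the metric $\frac t4\, g_{u(t)}$ and has shape operator
$$
S = \frac{1}{2t} \left(\id + \theta A_{u(t)}\right), \qquad \text{where } A_u = g_u^{-1}\, \partial_u g_u .
$$
The tensors $A_u$ and their first derivatives, both in $u$ and on $(\sph^m, g_u)$, are bounded independently of $\theta$.  Let $X$, $Y$ be orthonormal vectors tangent to the level set.  The Riccati, Gauss and Codazzi equations give, respectively,
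\begin{align*}
\sec(X, \partial_t) &= -\langle (\partial_t S + S^2) X, X \rangle = \frac{1 + O(\theta)}{4 t^2}, \\
\sec(X, Y) &\geq \frac{4 k_0}{t} - O(t^{-2}), \\
|\langle R(X,Y) \partial_t, X \rangle| &\leq 2\, |\nabla S| \leq C_1\, \theta\, t^{-3/2},
\end{align*}
with constants depending only on $\gamma$.  Every $2$-plane has an orthonormal basis of the form $X$, $aY + b\, \partial_t$.  Since $t \geq \theta^{-1}$, its curvature is, for small $\theta$, at least
$$
\frac{2 k_0}{t}\, a^2 + \frac{1}{8 t^2}\, b^2 - 2 C_1 \theta\, t^{-3/2}\, |ab| ,
$$
and this is positive once $4 C_1^2 \theta^2 < k_0$.
\end{proof}

Fix such a $\theta$, and let $k_1 > 0$ be a lower bound for the sectional curvature of this metric on the compact set $\{t \leq T+1\}$.

\subsection{Closing up the cap} \hspace*{1mm}\\
\label{SS:Close}

Fix any $\eta$ with $0 < \eta < F'(T+3)$, and define $c > 0$ by the condition that $\eta\,(t + c) = F(t)$ at $t = T+2$.  For small $\delta > 0$, set
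$$
S_\delta(t) = \frac{\eta}{\delta} \sin\big(\delta (t + c)\big) \qquad \text{and} \qquad L = \frac{\pi}{2\delta} - c .
$$

\begin{lem}
\label{L:profile}
For all sufficiently small $\delta$, there is a smooth, increasing function $F_\delta$ on $[0,L]$ which equals $F$ on $[0, T+1]$, equals $S_\delta$ on $[T+3, L]$, and satisfies
$$
F_\delta'' + \delta^2 F_\delta \leq 0 \qquad \text{and} \qquad (F_\delta')^2 + \delta^2 F_\delta^2 \leq 1 .
$$
\end{lem}

\begin{proof}
As $\delta \to 0$, the function $S_\delta$ converges to $\eta\,(t+c)$ on compact sets.  By the choice of $\eta$ and $c$, there is an $a > 0$ such that, for small $\delta$, the difference $v = F - S_\delta$ satisfies $v(T+1) < -a$ and $v(T+3) > a$.  Let $\chi$ be a smooth, convex function with $\chi(v) = |v|$ for $|v| \geq a$, and define $F_\delta$ on $[T+1, T+3]$ to be the regularised minimum
$$
F_\delta = \tfrac12 \left(F + S_\delta - \chi(v)\right).
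$$
This joins smoothly with $F$ on the left and with $S_\delta$ on the right.  With $\nu = \frac12 (1 - \chi'(v)) \in [0,1]$, one has $F_\delta' = \nu F' + (1 - \nu) S_\delta' > 0$.  For small $\delta$, the inequality $F'' \leq -\delta^2 F$ holds on $[0, T+3]$.  Hence, on $[T+1, T+3]$,
$$
F_\delta'' \leq \nu F'' + (1 - \nu) S_\delta'' \leq -\frac{\delta^2}{2} \left(F + S_\delta - v \chi'(v)\right) \leq -\delta^2 F_\delta,
$$
where the last step uses $v \chi'(v) \leq |v| \leq \chi(v)$.  The first inequality of the lemma thus holds on all of $[0,L]$.  It implies that $(F_\delta')^2 + \delta^2 F_\delta^2$ is non-increasing, and this function equals $1$ at $t = 0$.
\end{proof}

\begin{prop}
\label{P:main}
Let $\vphi \in \Diff^+(\sph^m)$ be admissible.  For every sufficiently small $\eta > 0$, the twisted sphere $\Sigma_\vphi$ carries a family of metrics $g^\delta$ with $\sec \geq 1$ which, as $\delta \to 0$, converge to $X^{m+1}_\eta$ in the Gromov-Hausdorff topology and have diameter tending to $\pi$.  Outside two balls of radius $O(\delta)$, the metric $g^\delta$ is isometric to that of $X_\eta^{m+1}$ outside two balls about the poles.  If $\vphi$ is $G$-equivariant and the path $\gamma$ is $G$-invariant, then $g^\delta$ is $G$-invariant.
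\end{prop}

\begin{proof}
Since $S_\delta$ is symmetric about $t = L$, the rule $F_\delta(2L - t) = F_\delta(t)$ extends $F_\delta$ smoothly to $[0, 2L]$.  Consider the metric
\begin{equation}
\label{E:final}
dt^2 + F_\delta(t)^2\, g_{u(t)} \qquad \text{on } (0, 2L) \times \sph^m .
\end{equation}
It extends smoothly over $t = 0$ in the chart $(t,y) \mapsto t y$, and over $t = 2L$ in the chart $(t,y) \mapsto (2L - t)\, \vphi(y)$.  The resulting closed manifold is $\Sigma_\vphi$, and the assertion about invariance is clear.

On $\{t \leq T+1\}$ the sectional curvature is at least $k_1$, which is independent of $\delta$.  On $\{t \geq T\}$ the metric is a warped product with the round metric $\vphi^* g_0$, so its curvature is at least $\delta^2$, by \eqref{E:warped} and Lemma \ref{L:profile}.  Let $g^\delta$ be $\delta^2$ times the metric \eqref{E:final}.  Then $\sec \geq 1$ whenever $\delta^2 \leq k_1$.

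With respect to $g^\delta$, the points $t = 0$ and $t = 2L$ are at distance $2L\delta = \pi - 2c\delta$.  The map $(t,y) \mapsto (\delta (t + c), \vphi(y))$ is an isometry from the complement of the balls of radius $\delta (T+3)$ about these points onto the complement of the balls of radius $\delta (T + 3 + c)$ about the poles of $X^{m+1}_\eta$.  The boundary spheres of these balls have intrinsic diameter $O(\delta)$, so removing the balls changes distances by $O(\delta)$.  Therefore, the Gromov-Hausdorff distance between the two spaces is $O(\delta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:A}]
Let $\sigma = \sigma_\beta$ be the diffeomorphism of $\sph^6$ given by Theorem \ref{T:models}(a), so that every homotopy $7$-sphere is diffeomorphic to $\Sigma_{\sigma^k}$ for some $k \in \{1, \dots, 28\}$.  Let $\gamma$ be the $\SO(3)$-invariant path from $g_0$ to $\sigma^* g_0$ given by Theorem \ref{T:C}.  The concatenation of $\gamma, \sigma^* \gamma, \dots, (\sigma^{k-1})^* \gamma$ is an invariant path of positively curved metrics from $g_0$ to $(\sigma^k)^* g_0$.  Now apply Proposition \ref{P:main}, with $\eta$ small enough for all $28$ values of $k$.
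\end{proof}

\begin{proof}[Proof of Corollary \ref{C:B}]
Let $\Sigma$ be an exotic $7$-sphere and $T^k$ a flat torus of dimension $k = n - 7$.  By Theorem \ref{T:A}, both $\Sigma \times T^k$ and $\sph^7 \times T^k$ carry non-negatively curved metrics converging to $X^7_\eta \times T^k$.  It is classical that these manifolds are not diffeomorphic.  Indeed, for $k \geq 1$, a diffeomorphism could be composed with an automorphism of $T^k$ so as to induce the identity on $\pi_1 = \Z^k$, and would then lift to a diffeomorphism $\Sigma \times T^{k-1} \times \R \to \sph^7 \times T^{k-1} \times \R$.  This would yield an $h$-cobordism between $\Sigma \times T^{k-1}$ and $\sph^7 \times T^{k-1}$, which is a product because the Whitehead group of $\Z^{k-1}$ vanishes \cite{BHS}.  By induction, $\Sigma$ would be standard.
\end{proof}

\subsection{Higher dimensions} \hspace*{1mm}\\
\label{SS:Higher}

The cap of Lemma \ref{L:neck} can equally well be inserted into a complex projective space.

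\begin{prop}
\label{P:CP}
If $\vphi \in \Diff^+(\sph^{2k-1})$ is admissible, $k \geq 2$, then for every $\ve > 0$ the manifold $\CP^k \# \Sigma_\vphi$ admits a metric with $\sec \geq 1$ and $\diam > \pi/2 - \ve$.
\end{prop}

\begin{proof}
Put $H(t) = \delta^{-1} \cos(\delta (t+c))$.  The metric $dt^2 + F_\delta^2\, g_0 + H^2 d\phi^2$ on $[T, L) \times \sph^{2k-1} \times \sph^1$ closes up smoothly at $t = L$ to give a metric on $\sph^{2k-1} \times \DD^2$.  The first three quantities in \eqref{E:warped} are at least $\delta^2$.  So is the fourth, since the function
$$
F_\delta' \sin(\delta(t+c)) - \delta F_\delta \cos(\delta(t+c))
$$
is non-increasing by Lemma \ref{L:profile} and vanishes at $L$, hence is non-negative.  The quotient by the free, diagonal circle action is the complement of a ball in $\CP^k$, and it inherits a metric with $\sec \geq \delta^2$.

On $[T, T+1] \times \sph^{2k-1}$, the quotient metric is obtained from $dt^2 + F^2 g_0$ by multiplying by $H^2/(H^2 + F^2)$ in the direction of the Hopf fibres.  This factor tends to $1$ in $C^2$ as $\delta \to 0$.  For small $\delta$, a fixed cut-off function can therefore be used to make the metric equal to $dt^2 + F^2 g_0$ near $t = T$, while keeping $\sec \geq k_1/2$ on this region.  Attaching the cap $\{t \leq T\}$ of Lemma \ref{L:neck} via $\vphi$ produces a metric on $\CP^k \# \Sigma_\vphi$ with $\sec \geq \delta^2$ and diameter at least $L = \frac{\pi}{2\delta} - c$.  It remains only to rescale.
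\end{proof}

\begin{proof}[Proof of Theorem \ref{T:D}]
In (a), it is trivial that (ii) implies (i), and (i) implies (iii) by \cite{GS} and \cite{Hi}.  For $n = 5, 6$, every homotopy sphere is standard \cite{KM}.  For $7 \leq n \leq 10$, Theorem \ref{T:models} shows that the kernel of $\alpha$ on $\Theta_n$ is generated by spheres of the form $\Sigma_{\sigma_\beta}$.  As the admissible diffeomorphisms form a group, every element of the kernel is $\Sigma_\vphi$ for some admissible $\vphi$, and (ii) follows from Proposition \ref{P:main}.  Part (b) follows in the same way from Theorem \ref{T:models}(a) and (d).

For (c), apply Proposition \ref{P:CP} to the exotic spheres of Theorem \ref{T:models}(b).  The resulting manifolds are homeomorphic to $\CP^4$ and $\CP^5$.  They are not diffeomorphic to them, since Kawakubo \cite{Kaw} has shown that the inertia group of $\CP^k$ is trivial for $k \leq 8$.  Orientations cause no difficulty, because $\CP^4$ has non-zero signature and $\CP^5$ has an orientation-reversing diffeomorphism.
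\end{proof}


\section{The Kreck-Stolz invariant of \texorpdfstring{$\Sigma_\vphi$}{the twisted spheres}}
\label{S:KS}

Suppose now that $m + 1 \equiv 3$ mod $4$, $m \geq 6$, and let $\vphi$ and $\gamma$ be as in Section \ref{S:Diam}.  For $k \geq 1$, let $\gamma_k$ be the concatenation of $\gamma, \vphi^* \gamma, \dots, (\vphi^{k-1})^* \gamma$.

\begin{lem}
\label{L:additive}
If $\theta$ is sufficiently small, then the Kreck-Stolz invariant of the metric \eqref{E:final} is a number $s(\gamma)$ which depends only on $\gamma$.  Moreover, $s(\gamma_k) = k\, s(\gamma)$.
\end{lem}

\begin{proof}
For arbitrary functions $f(t) > 0$ and $u(t)$ with $|f'| \leq 1$, the scalar curvature of $dt^2 + f^2 g_{u(t)}$ satisfies
\begin{equation}
\label{E:scal}
f^2 \scal = \scal(g_u) - m(m-1)(f')^2 - 2m f f'' + O\left(f |u'| + f^2 |u'|^2 + f^2 |u''|\right),
\end{equation}
where the error term depends only on $\gamma$ and is absent for $u \notin [0,1]$.  Let $F_*$ be a concave function on $[0,2L]$, symmetric about $L$, which equals $\sin t$ near $0$ and $\frac12$ on $[1, 2L-1]$.  Call a metric $dt^2 + F_*^2\, g_{u(t)}$ on $\Sigma_\vphi$ \emph{cylindrical} if $u$ passes from negative values to values greater than $1$ within $[1, 2L-1]$, with $|u'|$ and $|u''|$ so small on this interval that \eqref{E:scal} ensures $\scal > 0$.  Any two cylindrical metrics are joined through such metrics, by stretching the interval and then interpolating linearly.  They therefore have a common Kreck-Stolz invariant $s(\gamma)$.

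Now deform $F_\delta$ linearly to $F_*$ in \eqref{E:final}.  Each intermediate function $f$ is concave, equals $\sin t$ near $0$, is symmetric about $L$, and has $|f'| < 1$ on $(0,2L)$.  Hence, the scalar curvature is positive for $t \notin [\theta^{-1}, T]$.  On $[\theta^{-1}, T]$ one has $f \leq \frac12 \sqrt t$ and $0 \leq f' \leq \frac{1}{4\sqrt t}$, so that $(f')^2$ and the error term in \eqref{E:scal} are $O(\theta)$.  For small $\theta$, the metric \eqref{E:final} is thus joined to a cylindrical metric through metrics of positive scalar curvature.

A cylindrical metric for $\gamma_k$ is obtained by lining up $k$ copies of one for $\gamma$, removing adjacent caps and gluing the round cylinders of radius $\frac12$ which remain.  If, instead, the Gromov-Lawson connected sum is formed at the centres of adjacent caps, then these cylinders are joined by a rotationally symmetric neck of positive scalar curvature.  Such a neck can be written as $w(t)^{4/(m-1)} (dt^2 + \frac14 g_0)$, with $w = 1$ near both ends.  Positivity of the scalar curvature is a linear inequality in $w$, so $w$ can be deformed linearly to $1$.  The identity $s(\gamma_k) = k\, s(\gamma)$ now follows from the additivity of $s$.
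\end{proof}

\begin{proof}[Proof of Theorem \ref{T:E}]
By Theorem \ref{T:C} and Theorem \ref{T:models}(a) and (d), in each of the relevant dimensions there is an admissible $\vphi$ with $\mu(\Sigma_\vphi) \neq 0$, and hence $s(\gamma) \neq 0$.  In dimension seven, $\Sigma_\vphi$ can be taken to generate $\Theta_7$.  Let $d$ be the order of $\Sigma_\vphi$ in the finite group $\Theta_{m+1}$, and fix $j \in \{1, \dots, d\}$.  For $k = j, j + d, j + 2d, \dots$, the manifolds $\Sigma_{\vphi^k}$ are all diffeomorphic to $\Sigma_{\vphi^j}$.  By Proposition \ref{P:main} and Lemma \ref{L:additive}, they carry positively curved metrics with $|s| = k\, |s(\gamma)|$.  These values are distinct, so the metrics lie in distinct path components of the moduli space of metrics of positive scalar curvature, and all the more so of that of positively curved metrics.  The case $j = d$ is that of the standard sphere.
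\end{proof}


\begin{thebibliography}{CDNZ}

\bibitem[BHS]{BHS} H.\ Bass, A.\ Heller and R.\ G.\ Swan, \emph{The Whitehead group of a polynomial extension}, Publ.\ Math.\ IH\'ES \textbf{22} (1964), 61--79.

\bibitem[Ch]{Ch} J.\ Cheeger, \emph{Some examples of manifolds of nonnegative curvature}, J.\ Differential Geom.\ \textbf{8} (1973), 623--628.

\bibitem[CDN]{CDN} Z.\ Chen, S.\ Deng and J.\ Ni, \emph{Positive sectional curvature on all smooth 13-spheres}, arXiv:2611.10535.

\bibitem[CDNZ]{CDNZ} Z.\ Chen, S.\ Deng, J.\ Ni and H.\ Zhang, \emph{Positive sectional curvature on homotopy nine-spheres}, arXiv:2610.03298.

\bibitem[DHZ]{DHZ} S.\ Deng, Z.\ Hu and H.\ Zhang, \emph{Positive sectional curvature and non-isometric circle actions on a family of eleven-spheres}, arXiv:2609.32680.

\bibitem[De]{De} A.\ Dessai, \emph{On the moduli space of nonnegatively curved metrics on Milnor spheres}, preprint, 2017.

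\bibitem[DPR]{DPR} C.\ Dur\'an, T.\ P\"uttmann and A.\ Rigas, \emph{An infinite family of Gromoll-Meyer spheres}, Arch.\ Math.\ \textbf{95} (2010), 269--282.

\bibitem[EK]{EK} J.\ Eells and N.\ Kuiper, \emph{An invariant for certain smooth manifolds}, Ann.\ Mat.\ Pura Appl.\ \textbf{60} (1962), 93--110.

\bibitem[GG1]{GG1} F.\ Galaz-Garc\'ia, \emph{Positive sectional curvature on the exotic $8$-sphere and order-three homotopy $10$-spheres}, arXiv:2609.38126.

\bibitem[GG2]{GG2} F.\ Galaz-Garc\'ia, \emph{Positive sectional curvature on exotic spheres in infinitely many dimensions}, arXiv:2610.31528.

\bibitem[GKS]{GKS} S.\ Goette, M.\ Kerin and K.\ Shankar, \emph{Highly connected $7$-manifolds and non-negative sectional curvature}, Ann.\ of Math.\ \textbf{191} (2020), 829--892.

\bibitem[Go]{Go} M.\ J.\ Goodman, \emph{Moduli spaces of nonnegatively curved metrics on exotic spheres}, arXiv:2107.02310.

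\bibitem[GM]{GM} D.\ Gromoll and W.\ Meyer, \emph{An exotic sphere with nonnegative sectional curvature}, Ann.\ of Math.\ \textbf{100} (1974), 401--406.

\bibitem[GL]{GL} M.\ Gromov and H.\ B.\ Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann.\ of Math.\ \textbf{111} (1980), 423--434.

\bibitem[GS]{GS} K.\ Grove and K.\ Shiohama, \emph{A generalized sphere theorem}, Ann.\ of Math.\ \textbf{106} (1977), 201--211.

\bibitem[GW]{GW} K.\ Grove and F.\ Wilhelm, \emph{Metric constraints on exotic spheres via Alexandrov geometry}, J.\ Reine Angew.\ Math.\ \textbf{487} (1997), 201--217.

\bibitem[GZ]{GZ} K.\ Grove and W.\ Ziller, \emph{Curvature and symmetry of Milnor spheres}, Ann.\ of Math.\ \textbf{152} (2000), 331--367.

\bibitem[HLY]{HLY} Y.-H.\ He, Z.\ Liu and S.-T.\ Yau, \emph{Positive sectional curvature on all smooth 7-spheres}, arXiv:2609.29426.

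\bibitem[Hi]{Hi} N.\ Hitchin, \emph{Harmonic spinors}, Adv.\ Math.\ \textbf{14} (1974), 1--55.

\bibitem[Ka]{Ka} V.\ Kapovitch, \emph{Perelman's stability theorem}, Surv.\ Differ.\ Geom.\ \textbf{11} (2007), 103--136.

\bibitem[Kaw]{Kaw} K.\ Kawakubo, \emph{Inertia groups of low dimensional complex projective spaces and some free differentiable actions on spheres, I}, Proc.\ Japan Acad.\ \textbf{44} (1968), 873--875.

\bibitem[KM]{KM} M.\ Kervaire and J.\ Milnor, \emph{Groups of homotopy spheres: I}, Ann.\ of Math.\ \textbf{77} (1963), 504--537.

\bibitem[KS]{KS} M.\ Kreck and S.\ Stolz, \emph{Nonconnected moduli spaces of positive sectional curvature metrics}, J.\ Amer.\ Math.\ Soc.\ \textbf{6} (1993), 825--850.

\bibitem[LLY]{LLY} K.\ Liu, Z.\ Liu and S.-T.\ Yau, \emph{Strongly positively curved homotopy spheres from quaternionic gluing}, arXiv:2612.01142.

\bibitem[Ou]{Ou} Z.\ Ouyang, \emph{A positively curved metric on the Gromoll-Meyer sphere}, arXiv:2609.11484.

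\bibitem[Pe]{Pe} G.\ Perelman, \emph{Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers}, in: Comparison Geometry, MSRI Publ.\ \textbf{30} (1997), 157--163.

\bibitem[PW]{PW} C.\ Pro and F.\ Wilhelm, \emph{Stability, finiteness and dimension four}, arXiv:2006.02450.

\bibitem[Sp]{Sp} L.\ D.\ Speran\c{c}a, \emph{Pulling back the Gromoll-Meyer construction and models of exotic spheres}, Proc.\ Amer.\ Math.\ Soc.\ \textbf{144} (2016), 3181--3196.

\bibitem[Wi]{Wi} B.\ Wilking, \emph{Nonnegatively and positively curved manifolds}, Surv.\ Differ.\ Geom.\ \textbf{11} (2007), 25--62.

\end{thebibliography}

\end{document}
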